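\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\oo}{\mathsf{o}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\ve}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\om}{\omega}
\newcommand{\ti}{\tilde}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The dimension threshold for persistent tangencies]{The dimension threshold for positive density of persistent tangencies in homoclinic bifurcations of automorphisms of $\C^2$}
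\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
ABSTRACT. Consider a family $\{H_\mu\}_{\mu\in\D}$ of automorphisms of $\C^2$ that unfolds a homoclinic tangency of a saddle $p$. We show that if $p$ lies in a horseshoe of Hausdorff dimension at least $2$, then a larger horseshoe has persistent tangencies for a set of parameters of positive inferior density at $\mu=0$. No stable intersection is assumed and $H_0$ need not be generic. In holomorphic families the tangency may have any order. The bound $2$ is optimal.
\end{small}

\section{Introduction}

Newhouse \cite{Ne} discovered that the unfolding of a homoclinic tangency of a surface diffeomorphism creates open sets of maps with persistent tangencies. How much of the parameter space they occupy depends on the dimension of the horseshoe involved. Below dimension one, hyperbolicity has full density at a first bifurcation (Palis and Takens \cite{PT}). Moreira \cite{Mo} obtained positive density of persistent tangencies from stable intersections of Cantor sets. Moreira and Yoccoz \cite{MY1,MY2} then showed that such intersections exist generically above dimension one.

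For automorphisms of $\C^2$, persistent tangencies were first constructed by Buzzard \cite{Bu}, and criteria for stable intersection in the plane were given in \cite{Bi,AM1}. Avila, Lyubich and Zhang have announced that persistent tangencies appear in every unfolding of a dissipative quadratic tangency; see Dujardin \cite{Du}, who also treats degenerate tangencies. These are existence results, with no estimate of density.

The closest earlier work is that of Ara\'ujo and Moreira \cite{AM2}. They prove positive density under the hypothesis that the linearized stable and unstable Cantor sets have stable intersection at a prescribed relative scale. Ara\'ujo, Moreira and Zamudio \cite{AMZ} show that stable intersections are open and dense among abstract pairs of conformal Cantor sets whose dimensions add up to more than $2$. As explained in \cite[Appendix]{AM2}, their perturbations are not known to come from perturbations of the automorphism, so this does not give positive density even for generic automorphisms. Without perturbing, the strongest results we know for sums of nonlinear Cantor sets, assuming only that the dimension is large enough, give positive measure rather than interior \cite{ARW}. Here we obtain positive density from the dimension alone, with no perturbation.

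A \emph{horseshoe} is an infinite, totally disconnected basic set of saddle type. If $\Lambda$ is a horseshoe of $H_0$, we write $\Lambda_G$ for its continuation to a nearby $G\in Aut(\C^2)$, in the compact-open topology. Following \cite{AM2}, let $C_{pers}(\Lambda)$ be the set of small $\mu$ such that $W^s(\Lambda_G)$ and $W^u(\Lambda_G)$ have a tangency for every $G$ close to $H_\mu$.

Let $q$ be a homoclinic tangency of a saddle fixed point $p$ of $H_0$. We say that $\{H_\mu\}_{\mu\in\D}$ \emph{unfolds} it in either of the following cases.
\begin{enumerate}[(I)]
\item The family is $C^1$, the tangency is quadratic, and the relative displacement of the two invariant manifolds at $q$ has invertible real differential at $\mu=0$. This includes the generic unfoldings of \cite{AM2}.
\item The family is holomorphic in $\mu$, and the tangency, of any order, does not persist for all small $\mu$.
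\end{enumerate}

\begin{theorem}\label{main}
Let $\{H_\mu\}_{\mu\in\D}$ be a family of automorphisms of $\C^2$ unfolding a homoclinic tangency of $p$, and let $\Lambda\ni p$ be a horseshoe of $H_0$.
\begin{enumerate}[(a)]
\item If $HD(\Lambda)\ge2$, there are a horseshoe $\hat\Lambda\supset\Lambda$ of $H_0$ and $c>0$ such that, for every small $r$, the set $C_{pers}(\hat\Lambda)\cap r\D$ contains a disk of radius $cr$. In particular
\[
\liminf_{r\to0}\frac{\operatorname{Leb}(C_{pers}(\hat\Lambda)\cap r\D)}{\operatorname{Leb}(r\D)}>0 .
\]
The horseshoe $\hat\Lambda$ does not depend on the unfolding.
\item If $HD(\Lambda)<2$, then $C_{pers}(\Lambda)$ is disjoint from a neighborhood of $0$.
\end{enumerate}
\end{theorem}

Thus some horseshoe containing $p$ has persistent tangencies with positive inferior density if and only if some horseshoe containing $p$ has dimension at least $2$. The hypothesis of \cite{AM2} implies $HD(\Lambda)\geq2$, because it gives a difference of the two Cantor sets with nonempty interior. Since $H_0$ is never perturbed, the theorem applies inside any family of complex H\'enon maps, dissipative or conservative. Unlike \cite{AM2}, we enlarge the horseshoe, by adding orbits that pass near $q$. We do not know whether one can always take $\hat\Lambda=\Lambda$.

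The idea is to follow at once all pairs of pieces of two Cantor sets that nearly meet. If their weighted number has grown at almost the maximal rate for a long time, then their relative translations are almost uniformly distributed (Theorem \ref{rigid}). This forces the growth to continue, so the Cantor sets intersect. Uniform distribution is proved by a drift argument modelled on those of Ratner \cite{Ra} and Benoist--Quint \cite{BQ}. It requires nonlinearity, which the tangency itself supplies. Limit geometries and relative configurations come from \cite{MY1,AM1}, and the implicit description of iterates from \cite{PY}. Selecting pieces by a Marstrand-type estimate at many scales is an idea found in \cite{MY1,PS,HS}.

Section \ref{sec2} sets up the notation and the distortion estimates. Section \ref{sec3} studies orbits passing near the tangency. In Section \ref{sec4} we construct a weighted family of renormalizations, and in Section \ref{sec5} we prove its rigidity. Part (a) of Theorem \ref{main} is proved in Section \ref{sec6}, and part (b) in the Appendix.

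\section{Preliminaries}\label{sec2}

We write $H=H_0$, $\D_r=r\D$ and $r_0=10^{-3}$. Complex derivatives are denoted by $\partial$. A prime always marks an object attached to $H^{-1}$.

\subsection{Horseshoes and tangencies}\label{sec21}

We use two standard facts. First, $HD(\Lambda)=d^u+d^s$, where $d^u$ is the value of $\alpha$ for which $-\alpha\log|DH|_{E^u}|$ has zero pressure, and $d^s$ is defined likewise from $H^{-1}$ (see \cite{Pe}). Hence $HD(\Lambda_G)$ is continuous in $G$, and a strictly larger horseshoe has strictly larger dimension. Second, finitely many horseshoes homoclinically related to $p$, together with finitely many transversal homoclinic orbits of $p$, lie in a single horseshoe (see \cite{Ne,An}).

Tangencies between stable and unstable manifolds of $\Lambda$ have finite order. Otherwise their parametrizations by $\C$ would be related by an injective map whose graph is a closed analytic curve, hence by a M\"obius map (Rad\'o's theorem). A finite pole would contradict Liouville's theorem, and an affine map would contradict transversality along $\Lambda$.

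Until the Appendix we assume $HD(\Lambda)\ge2$. Other pieces of $W^s(p)$ accumulate on the piece through $q$, and they cut $W^u(p)$ transversally near $q\notin\Lambda$ \cite[Lemma 6.4]{BLS}. Adding one such orbit, we may assume $HD(\Lambda)>2$.

Let $\lambda$ and $1/\lambda'$ be the unstable and stable eigenvalues of $p$. Take holomorphic coordinates $(z,w)$ on a small neighborhood of $p$, covering $\overline\D^2$, in which $H(z,0)=(\lambda z,0)$ and $H^{-1}(0,w)=(0,\lambda'w)$ near the origin. Some iterate $H^{n_0}=(Z,W)$ sends a point $(z_0,0)$ of the orbit of $q$ to $(0,w_0)$, with $|z_0|,|w_0|<r_0$. Then
\[
Z(y,0)=Z_0(y-z_0)^l(1+O(y-z_0)),\qquad Z_1:=\partial_wZ(z_0,0),\qquad l\ge2,\quad Z_0Z_1\ne0 .
\]
For $G$ near $H$, write $G^{n_0}=(Z_G,W_G)$. For small holomorphic functions $x,x'$ on $\D$ put
\begin{equation}\label{Phi}
\Phi(y)=x\big(W_G(y,x'(y))\big)-Z_G(y,x'(y)),\qquad y\text{ near }z_0 .
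\end{equation}
If $0$ is a critical value of $\Phi$, then $G^{n_0}\{w=x'(z)\}$ is tangent to $\{z=x(w)\}$.

\begin{lemma}\label{crit}
Let $\Phi,\ti\Phi$ be close to a fixed holomorphic function, defined near a closed disk $U$ and without critical points on its boundary. If $v$ is a critical value of $\Phi|_U$, then $\ti\Phi|_U$ has a critical value $\ti v$ such that $\ti v-v$ lies in the convex hull of $(\ti\Phi-\Phi)(U)$.
\end{lemma}
\begin{proof}
The critical points of $\Phi+\tau(\ti\Phi-\Phi)$ in $U$ are the roots of a monic polynomial depending analytically on $\tau\in[0,1]$. Follow one of them along a continuous, piecewise analytic path $y_\tau$. The critical value has derivative $(\ti\Phi-\Phi)(y_\tau)$.
\end{proof}

Let $\Phi_\mu$ be the function \eqref{Phi} for $G=H_\mu$ and the local invariant manifolds of the continuation of $p$. In case (I) its critical value is $\Phi_\mu(z_0)+O(|\mu|^2)=B\mu+o(|\mu|)$, with $B\in GL(\R^2)$. In case (II) some critical value is a nonzero Puiseux series vanishing at $0$. In both cases there is $\varkappa>0$ with the following property, which is all we use about the speed of the unfolding.
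\begin{enumerate}[(U)]
\item[(U)] Given $C_1>c_1>0$, there are $C,c>0$ such that, for every small $r$ and every disk of radius $c_1r$ in $\D_{C_1r}$, the parameters for which $\Phi_\mu$ has a critical value in that disk include a disk of radius $cr^\varkappa$ in $\D_{Cr^\varkappa}$.
\end{enumerate}

\subsection{Branches and limit geometries}

\begin{definition}
A \emph{branch} $a$ of \emph{time} $n_a\geq 1$ is a pair of functions $A_a,B_a$, holomorphic near $\overline\D^2$ with values in $\D_{r_0}$, such that
\[
H^{n_a}(A_a(z,w),w)=(z,B_a(z,w)).
\]
\end{definition}

A branch maps a vertical strip onto a horizontal one. The function $A_a$ is univalent in $z$, and $B_a$ in $w$. By analytic continuation, distinct branches of the same time have disjoint vertical strips and disjoint horizontal strips. By the contraction principle, $a$ followed by $b$ is a branch $ab$. Branches persist under perturbation of $H$. After exchanging the coordinates, they are also branches of $H^{-1}$, so everything below has a primed version. Replacing $H$ by an iterate, we assume that the orbits near $p$ form a branch $\oo$ of time $1$.

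A \emph{leaf} is a pair $\te=(\gamma,k)$, where $\gamma:\D\to\D_{r_0}$ is holomorphic and $k:\D\to\C$ is univalent, with $k(0)=0$ and $\partial k(0)=1$. It represents the graph of $\gamma$ with a coordinate $k$ on it. For a branch $a$, the equation $f(z)=A_a(z,\gamma(f(z)))$ defines a univalent map $f=f_{\te,a}:\D\to\D_{r_0}$. We define a leaf $\te a$ and numbers $c(\te,a)$, $d(\te,a)$ by
\[
\gamma_{\te a}(z)=B_a(z,\gamma(f(z))),\qquad k\circ f=c(\te,a)+d(\te,a)\,k_{\te a}.
\]
Then
\[
d(\te,ab)=d(\te,a)d(\te a,b),\qquad c(\te,ab)=c(\te,a)+d(\te,a)c(\te a,b).
\]
Koebe's theorem gives $|c|,|d|\le2r_0$. For $|w|<r_0$ let $\te^w=(w,\mathrm{id})$, so that $f_{\te^w,a}=A_a(\cdot,w)$. Note that $\te^0\oo=\te^0$ and $d(\te^0,\oo)=1/\lambda$.

For two leaves put
\[
\ve=\ve(\te,\ti\te)=\|\ti\gamma-\gamma\|_{\D_{1/2}},\qquad \dist(\te,\ti\te)=\ve+\|\log(\partial\ti k/\partial k)\|_{\D_{1/2}} .
\]
This distance is bounded. Cauchy's estimates in the defining equations give
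\begin{equation}\label{basic}
\|f_{\ti\te,a}-f_{\te,a}\|_\D\le\ve,\qquad \ve(\te a,\ti\te a)\le\ve/10,\qquad |\gamma_{\ti\te a}-\gamma_{\te a}|\asymp_a|\ti\gamma-\gamma|\circ f_{\te,a}.
\end{equation}
They also show that there is a least constant $L(a)<\infty$ with $\|\log(\partial f_{\ti\te,a}/\partial f_{\te,a})\|_\D\le L(a)\ve$ for all leaves. The logarithm of the derivative of a univalent function on $\D$ is $5$-Lipschitz on $\D_{r_0}$. So, if $a$ is a product of $n$ branches, the chain rule gives
\begin{equation}\label{Lip}
L(ab)\le L(a)+10^{-n}(L(b)+5).
\end{equation}

\begin{lemma}\label{dist}
If $a$ is a product of $n$ branches, each with $L\le L_1$, then for some $C=C(L_1)$ we have $L(a)\le C$ and
\[
\dist(\te a,\ti\te a)\le C2^{-n}\dist(\te,\ti\te),\qquad
|c(\ti\te,a)-c(\te,a)|+\Big|\frac{d(\ti\te,a)}{d(\te,a)}-1\Big|\le C\dist(\te,\ti\te).
\]
\end{lemma}
\begin{proof}
The bound on $L(a)$ follows from \eqref{Lip}. It gives the last inequality, because $c=k(f(0))$ and $d=\partial k(f(0))\partial f(0)$. By the Schwarz lemma, one branch replaces $E=\|\log(\partial\ti k/\partial k)\|_{\D_{1/2}}$ by at most $E/10+2(L_1+5)\ve$. Now iterate, using \eqref{basic}.
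\end{proof}

In particular, a left-infinite word in finitely many branches determines a leaf. Its coordinate $k$ is a limit geometry.

Choose $0<\alpha<d^u$ and $0<\alpha'<d^s$ with $2<\alpha+\alpha'<3$. By the graph transform, each point of $\Lambda$ close enough to $p$ and fixed by $H^n$, with $n$ large, is the unique fixed point of a branch $a$ of time $n$. By bounded distortion, $|d(\te,a)|$ is uniformly comparable to $|DH^n|_{E^u}|^{-1}$ at that point. The pressure at $\alpha$ is positive, so $\sum_a\inf_\te|d(\te,a)|^\alpha\to\infty$ with $n$. We therefore get a finite set $\A$ of branches of equal time, with probabilities $\pi_a\le\inf_\te|d(\te,a)|^\alpha$. We choose $\A'$ in the same way.

For any leaf $\te$ and independent random letters $a_i\in\A$,
\begin{equation}\label{frost}
\operatorname{Prob}\big(|\lim_n c(\te,a_1\cdots a_n)-\zeta|\le R\big)\le CR^\alpha\qquad(\zeta\in\C,\ R>0).
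\end{equation}
To see this, stop each word when $|d(\te,\cdot)|$ first drops below $R$. A stopped word has probability at most $R^\alpha$. The disks of center $c$ and radius $|d|/4\asymp R$ are disjoint by Koebe's theorem, so boundedly many stopped words contribute.

Constants depending only on $H$, the chart, $\A$ and $\A'$ will be called \emph{basic}. Fix a basic $L_0$ such that all words in $\A\cup\{\oo\}$ have $L\le L_0-1$, and call a branch \emph{tame} if $L\le L_0$. By \eqref{Lip}, for any $a$ the branch $\oo^ja$ is tame when $j$ is large. For products of tame branches, the constant in Lemma \ref{dist} is basic.

\subsection{Polynomial approximation}

For two leaves let $h=\ti k\circ k^{-1}$ on $\D_{1/5}$. Suppose that their graphs are disjoint. Let $V$ be the oscillation of $\log|\ti\gamma-\gamma|$ on $\D_{1/2}$, and let $\ve Y$ be the uniform distance from $h$ to the polynomials of degree at most $N$. The \emph{irregularity} of the pair is
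\[
I(\te,\ti\te)=3V+\log^+Y .
\]
We also set $I(\te,\te)=0$.

\begin{lemma}\label{poly}
There are basic constants $N,I_0$ such that, writing $I=I(\te,\ti\te)$,
\[
I(\te a,\ti\te a)\le I+C_a\ \text{ for every branch }a,\qquad I(\te a,\ti\te a)\le\max(I-1,I_0)\ \text{ for }a\in\A\cup\{\oo\}.
\]
Moreover $\ve(\te a,\ti\te a)\ge c_ae^{-I}\ve(\te,\ti\te)$ with $c_a>0$.
\end{lemma}
\begin{proof}
Use the index $1$ for the new pair. The constants below do not depend on $N$. Since $\log|\ti\gamma-\gamma|$ is harmonic, \eqref{basic} gives $V_1\le V/10+C_a$ and $\ve_1\ge c_ae^{-V}\ve$. It also gives
\[
\ti c+\ti d\,h_1(\zeta)=h(c+d\zeta)+O(\ve).
\]
The points $c+d\zeta$ lie in $\D_{3r_0}$. Truncating the Taylor series of the difference between $h$ and its best approximation, we get $Y_1\le C_ae^V(e^{-N}Y+1)$. Hence
\[
I_1\le I-V-\min(N,\log^+Y)+C_a .
\]
Take $N\ge C_a+1$ for all $a\in\A\cup\{\oo\}$. If $V\ge N$ or $\log^+Y\ge N$, then $I_1\le I-1$. Otherwise $I_1\le5N=:I_0$.
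\end{proof}

We use the same $N$ and $I_0$ for $H^{-1}$.

\section{Branches passing near the tangency}\label{sec3}

Let $a,b$ be branches. Suppose that
\begin{equation}\label{fold}
Z(y,B_a(y,w))=A_b\big(z,W(y,B_a(y,w))\big)
\end{equation}
has a solution $y=y(z,w)$ close to $z_0$, holomorphic near $\overline\D^2$. Then $A_a(y,w)$ and $B_b(z,W(y,B_a(y,w)))$ define a branch $a*b$ of time $n_a+n_0+n_b$. We call it a \emph{fold}.

By Lemma \ref{dist}, the limit $\kappa(\te)=\lim\lambda^jd(\te,\oo^j)$ exists. It is continuous and bounded away from $0$ and $\infty$, and $\kappa(\te^0)=1$. For a fixed branch $e$,
\[
A_{\oo^ne}(z,w)=\lambda^{-n}\big(\kappa(\te^w)A_e(z,0)+o(1)\big)\qquad(n\to\infty).
\]
Suppose that $A_e(\cdot,0)$ has no zero in $\overline\D$. Take $a=\oo^m$ and $b=\oo^ne$, with $n$ large and $m$ large in terms of $n$. After rescaling $y-z_0$ by $\lambda^{-n/l}$, Rouch\'e's theorem gives a solution of \eqref{fold} with
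\begin{equation}\label{root}
y-z_0=\big(\lambda^{-n}\kappa(\te^{w_0})A_e(z,0)/Z_0\big)^{1/l}(1+o(1)).
\end{equation}
So the folds $\oo^m*\oo^ne$ exist. In the same way, the folds $e\oo^n*\oo^m$ exist if $B_e(0,\cdot)$ has no zero in $\overline\D$. If $A_e(0,0)\neq0$, the first condition is met on replacing $e$ by $e\oo^j$, which does not change $A_e(0,0)$. If $B_e(0,0)\ne0$, the second is met by $\oo^je$.

Folds allow us to prescribe derivatives.

\begin{lemma}[Steering]\label{steer}
Let $\mathcal A\subset\C^*$ be compact and $\delta>0$. For every small $\rho_1>0$ there is a finite set $\St$ of tame branches of equal time such that:
\begin{enumerate}[(i)]
\item for every leaf $\te$ and every $\zeta\in\mathcal A$, some $a\in\St$ has $|d(\te,a)/(\rho_1\zeta)-1|<\delta$;
\item $\dist(\te a,\te^0)<\delta$ and $I(\te a,\ti\te a)\le\max(I(\te,\ti\te),I_0)$ for all $a\in\St$.
\end{enumerate}
\end{lemma}
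\begin{proof}
Put $J(a)=\lim_j\lambda^{n_a+j}d(\te^0,a\oo^j)$. Then $J(\oo a)=J(a\oo)=J(a)$, and $J(a\oo^jb)\to J(a)J(b)$ as $j\to\infty$. We claim that the closed group $\mathcal G$ generated by the numbers $J(a)$ is $\C^*$.

Consider a fold $a*b$ of either type, with $n\to\infty$. At $z=w=0$, equation \eqref{fold} gives
\[
Z_0(y-z_0)^l\sim A_b(0,w_0)-Z_1B_a(z_0,0).
\]
Differentiating \eqref{fold} in $z$, with $b\oo^j$ in place of $b$, gives
\[
J(a*b)\sim\frac{\lambda^{n_0}\kappa(\te^{w_0})J(e)}{lZ_0(y-z_0)^{l-1}} .
\]
Thus $(J(a*b)/J(e))^l$ is asymptotic to $C_nA_e(0,0)^{1-l}$ for the first type and to $C_n'B_e(0,0)^{1-l}$ for the second, with $C_n,C'_n$ independent of $e$. So $\mathcal G$ contains the $(l-1)$-th powers of all ratios of nonzero numbers $A_e(0,0)$, and likewise for $B_e(0,0)$. Now $A_e(0,0)=c(\te^0,e)$. By \eqref{frost} and its primed version, $HD(\mathcal G)\ge\max(\alpha,\alpha')>1$. Proper closed subgroups of $\C^*$ have dimension at most $1$, so the claim follows.

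Consequently, any finite subset of $\C^*$ is approximated by ratios $J(a_i)/J_*$ with a common denominator. Apply this to a fine net of a large annulus, and append letters $\oo$ so that the $a_i$ have equal time $n$. Uniformly in $\te$,
\[
d(\te,\oo^ja_i\oo^j)\sim\kappa(\te)\lambda^{-n-2j}J(a_i)\qquad(j\to\infty).
\]
Take $\St=\{\oo^ja_i\oo^j\}$, where $1\le|\lambda^{-n-2j}J_*|/\rho_1<|\lambda|^2$. This gives (i). Since $j\to\infty$ as $\rho_1\to0$, tameness and (ii) follow from \eqref{Lip} and Lemmas \ref{dist} and \ref{poly}.
\end{proof}

Folds also turn a small separation between two leaves into a much larger, explicit difference between their coordinates.

\begin{lemma}\label{pole}
There are arbitrarily large $\zeta_*\in\C$ with the following property. For every $\eta>0$ there is a tame fold $g$ such that, whenever $I(\te,\ti\te)\le I_0$, the pair $(\te g,\ti\te g)$ satisfies
\[
\big\|h-P-\beta(\zeta-\zeta_*)^{1-l}\big\|_{\D_{1/5}}+\ve\le\eta|\beta|
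\]
for some $\beta\in\C$ and some polynomial $P$ of degree at most $N$.
\end{lemma}
\begin{proof}
Take $g=\oo^m*\oo^ne$ and $\zeta_*=-lA_e(0,0)/\partial_zA_e(0,0)$. Replacing $e$ by $e\oo^j$ makes $\zeta_*$ as large as we wish. Fix $e$ and let $n\to\infty$, with $m$ so large that $g$ is tame. We may assume $\te\ne\ti\te$.

Use the index $1$ for the pair $(\te\oo^m,\ti\te\oo^m)$. Its irregularity is at most $I_0$, and both leaves tend to $\te^0$. Write $f_{\te,g}=f_{\te,\oo^m}\circ y$ and $d_1=\partial(k_1\circ y)(0)$, and define $\ti y,\ti d_1$ similarly. Then $k_1(y(z))$ is an affine function of $\zeta=k_{\te g}(z)$. By \eqref{root},
\[
y-z_0=d_1(\zeta-\zeta_*+o(1)),\qquad \ti y-y=o(d_1),\qquad \ti d_1\sim d_1\to0 .
\]
Let $\beta_1=(\ti\gamma_1-\gamma_1)(z_0)$. Bounded irregularity gives $|\beta_1|\asymp\ve_1$ and $(\ti\gamma_1-\gamma_1)(y)\sim\beta_1$. Subtracting the equations for $y$ and $\ti y$, we find
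\[
\ti y-y\sim-\frac{Z_1\beta_1}{lZ_0(y-z_0)^{l-1}} .
\]
The new $h$ is $\ti k_1(\ti y)/\ti d_1$ plus a constant, and
\[
\ti k_1(\ti y)=h_1(k_1(y))+(\ti y-y)(1+o(1)).
\]
The first term is a polynomial of degree at most $N$ in $\zeta$, up to $O(\ve_1)$. So $h$ has the required form with error $o(|\beta|)$, where
\[
\beta=-Z_1\beta_1/(lZ_0d_1^{l-1}\ti d_1),\qquad |\beta|\asymp\ve_1|d_1|^{-l}.
\]
Finally, the new $\ve$ is $O(\|\ti y-y\|+\ve_1)=O(\ve_1|d_1|^{1-l})=o(|\beta|)$.
\end{proof}

\section{A weighted family of renormalizations}\label{sec4}

\subsection{Configurations}

A \emph{configuration} is $u=(\om,t)$, where $\om=(\te,\te',s,s')$, $s,s'\in\C^*$ and $t\in\C$. It places two leaves in one plane by the maps $t+sk$ and $s'k'$. We let $\dist(\om,\ti\om)$ be the sum of the distances between the four components. For a pair $v=(a,a')$ of branches of $H$ and $H^{-1}$, put
\[
x_u(v)=t+s\,c(\te,a),\qquad x_u'(v)=s'c'(\te',a'),\qquad \Gamma_u(v)=x_u(v)-x_u'(v),
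\]
and $s_v=s\,d(\te,a)$, $s'_v=s'd'(\te',a')$, $r_v=|s_v|+|s_v'|$.

We shall compare two configurations $u,\ti u$ whose scales are near $1$, along products of tame branches. Let $h_v,\ve_v$ refer to the pair $(\te a,\ti\te a)$, and define
\[
Q_v\big(x_u(v)+s_v\zeta\big)=x_{\ti u}(v)+\ti s_vh_v(\zeta),\qquad|\zeta|<1/8 .
\]
Define $Q_v'$ in the same way, and let $O_v$ be the intersection of the two disks of definition. Set
\[
\Delta_v=Q_v-Q_v'\ \text{ on }O_v,\qquad \sigma_v=\ve_v+\ve_v',\qquad D_v=\|\partial\Delta_v\|_{O_v}+\sigma_v .
\]
For the empty pair we drop the index, and write $D=D(u,\ti u)$.

The map $Q_v$ sends $t+sk(f_{\te,a}(z))$ to $\ti t+\ti s\ti k(f_{\ti\te,a}(z))$, and $\partial Q_v=1+O(\dist(\om,\ti\om))$. The same holds for $Q_v'$. Hence, if the pair $\y$ extends $v$, then $O_\y\subset O_v$, and \eqref{basic} and Lemma \ref{dist} give
\begin{equation}\label{nested}
|\Delta_\y-\Delta_v|\le Cr_v\sigma_v,\qquad|\partial\Delta_\y-\partial\Delta_v|\le C\sigma_v\qquad\text{on }O_\y .
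\end{equation}
If $x_u(\y),x_u'(\y)\in O_v$, they also give
\begin{equation}\label{drift}
\Gamma_{\ti u}(\y)-\Gamma_u(\y)=\Delta_v(x_u(\y))+O\big(r_v\sigma_v+\dist(\om,\ti\om)|\Gamma_u(\y)|\big).
\end{equation}
The constants in both estimates are basic.

Let $\B$ be a finite set of pairs $b=(a_b,a_b')$, called \emph{letters}, and let $\rho,\delta<r_0$. Let $\Omega$ be the compact set of triples formed by a left-infinite word in $\B$ (the \emph{past}) and scales $s,s'$ with $|s-1|,|s'-1|\le\delta$. The past determines leaves $\te,\te'$, so points of $\Omega\times\C$ are configurations. The renormalization $T_b$ appends $b$ to the past and replaces $(s,s',t)$ by
\[
\rho^{-1}\big(s_b,\ s'_b,\ \Gamma_u(b)\big).
\]
The \emph{window} is $\W=\Omega\times\D_{1/100}$. Since $|\Gamma_u(b)-t|\le5r_0$, outside the window $T_b$ multiplies $|t|$ by at least $500$.

Given $c_0>0$, configurations $u,\ti u\in\W$ and a real line $\ell\subset\C$, call a letter $b$ \emph{flat} if $T_bu\in\W$ and some word $\y$ beginning with $b$ satisfies
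\[
\dist\big(\Gamma_{\ti u}(\y)-\Gamma_u(\y),\ell\big)+\dist(\om,\ti\om)|\Gamma_u(\y)|<c_0D(u,\ti u).
\]

\begin{proposition}\label{system}
There are $\B,\rho,\delta,c_0$ and continuous functions $p_b:\Omega\to[0,1]$, with $\sum_bp_b=1$, such that:
\begin{enumerate}[(P1)]
\item The $a_b$ are products of tame branches and have equal time, and so do the $a_b'$. If $p_b(\om)>0$, the scales of $T_b\om$ are within $\delta/2$ of $1$.
\item If $n\ge2$ and $\dist(\om,\ti\om)\le n^{-7}$, then $p_b(\ti\om)\ge(1-Cn^{-3})p_b(\om)-Ce^{-n^2}$.
\item $I(\te,\ti\te)$ and $I'(\te',\ti\te')$ are bounded for $\om,\ti\om\in\Omega$.
\item Each \emph{weight} $\varpi_b=\rho^{-2}p_b$ is at most $1/2$. If $u,\ti u\in\W$ and $\dist(\om,\ti\om)\le c_0$, then for every line $\ell$ we have $\sum_{b\text{ flat}}\varpi_b(\om)\le1/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We fix poles $\zeta_*,\zeta_*'$ as in Lemma \ref{pole} and a large constant $K$, all of them basic. We then choose, in this order, small numbers $\tau$ and $\eta$, the folds $g,g'$ of Lemma \ref{pole}, small numbers $r=\delta$ and $\rho_1$, large integers $M_1$ and $M_2$, and finally $c_0$.

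\smallskip\noindent\emph{Step 1: random blocks.}
We build a random word block by block. If $a$ consists of the first $i-1$ blocks, the $i$-th block is $a^-ga^+$. Here $a^-$ is obtained by drawing independent letters of $\A$ until $|d(\te^0,aa^-g)|\le r^i/\tau$, and $a^+$ by drawing letters until $|d(\te^0,aa^-ga^+)|\le r^i$. Since $g$ is tame, both inequalities are equalities up to basic factors. The word $a^-$ is as long as we wish when $r$ is small. We do the same, independently, for $H^{-1}$, and from now on a block means a pair. A \emph{stretch} consists of $M_1$ blocks.

Attach to a stretch two independent numbers $S,S'$, uniformly distributed in $1\le|\zeta|\le2$ and independent of the words. The scales $S_i=S\,d(\te^0,a)/r^{i-1}$ and $S_i'$ at the start of the $i$-th block then have bounded densities on a fixed annulus.

Given the $i$-th block, draw a second block independently after the same prefix, and write $\operatorname{Prob}^*$ for its law. Let $X_1$ be the difference between the two values of $c(\te^0a,a^-g)$, and $X$ the difference between the two values of $c(\te^0a,a^-ga^+)$. Define $X_1',X'$ likewise. For an angle $\phi$, put
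\begin{align*}
m_i^\phi={}&K\tau^{\alpha+\alpha'}\operatorname{Prob}^*\big(|S_iX_1-S_i'X_1'|\le Kr/\tau\big)\\
&+\operatorname{Prob}^*\big(|S_iX-S_i'X'|\le Kr,\ \dist(S_iX,\R e^{\mathrm i\phi})\le Kr\big).
\end{align*}
The two blocks may coincide, so $m_i^\phi$ has a positive lower bound independent of $M_1$.

We average over $S,S'$ with the words fixed. If $\max(|X_1|,|X_1'|)\asymp R$, the first event has probability at most $C(r/\tau R)^2$. If $\max(|X|,|X'|)\asymp R$, the second has probability at most $C(r/R)^3$. By \eqref{frost}, either maximum is at most $R$ with $\operatorname{Prob}^*$-probability at most $C(R+C_1r)^{\alpha+\alpha'}$, where $C_1$ depends on $g,g',\tau$. Summing over dyadic $R$ and using $2<\alpha+\alpha'<3$, we get
\[
\mathbb E\,m_i^\phi\le C\tau^{\alpha+\alpha'-2}r^2+C_2(g,g',\tau)\,r^{\alpha+\alpha'},
\]
with $C$ basic. Choosing $\tau$, and later $r$, makes this at most $r^2/10$. By Jensen's inequality,
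\begin{equation}\label{jensen}
\mathbb E\log(m_i^\phi/r^2)\le-2 .
\end{equation}

\smallskip\noindent\emph{Step 2: the letters.}
Take $M_2$ independent stretches, and number their $M=M_1M_2$ blocks consecutively. Fix a finite $r$-dense set of angles. By \eqref{jensen}, the law of large numbers and Fubini's theorem, for large $M_2$ we can fix the numbers $(S,S')$ of all the stretches so that
\begin{equation}\label{keep}
\prod_{i=1}^Mm_i^\phi\le r^{2M}e^{-M}\qquad\text{for all these angles}
\end{equation}
holds with probability at least $1/2$.

Let $\St,\St'$ be given by Lemma \ref{steer}, for a large basic annulus and precision $\delta/4$. Before the $j$-th stretch insert a branch of $\St$, chosen as a function of the preceding word, so that the word $a$ ending with it satisfies
\[
d(\te^0,a)=\rho_1^jr^{(j-1)M_1}S\,(1+O(\delta)),
\]
where $S$ is the number attached to that stretch. Do the same for $H^{-1}$. We call the resulting random pair of words a \emph{body}.

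Its two times are at most $CM$. So there is a set of bodies of probability at least $1/(CM^2)$ which satisfy \eqref{keep} and have the same pair of times. We keep only these, and normalize their probabilities.

Put $\rho=\rho_1^{M_2+1}r^M$. A letter is a kept body followed by an element of $\St\times\St'$. Given $\om$, we choose the last branch in $\St$ with probability proportional to $\psi(\delta/2-|s_b/\rho-1|)$, where $\psi(x)=e^{-1/x}$ for $x>0$ and $\psi(x)=0$ otherwise. We choose the one in $\St'$ likewise. This defines $p_b$; if a pair of branches is obtained in several ways, the probabilities are added.

By Lemma \ref{steer}, the normalizing sums are at least $\psi(\delta/4)$. Property (P1) is clear. Property (P2) holds because $\log\psi$ is $O(n^4)$-Lipschitz where $x\ge n^{-2}/2$, while $\psi(x)\le e^{-n^2}$ for $x\le n^{-2}$.

Suppose that the first components of two pasts differ somewhere. Just after the last difference, the two graphs lie in disjoint compact strips, so $I$ is bounded there. Since $a^-$ is long, Lemmas \ref{poly} and \ref{steer} show that going from the entrance of one fold $g$ to the entrance of the next replaces $I$ by at most $\max(I-1,I_0)$. This proves (P3). Moreover, if $\dist(\om,\ti\om)\le c_0$, the pasts share many final letters. Then $I,I'\le I_0$ at the entrance of every fold $g,g'$ of the next letter.

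\smallskip\noindent\emph{Step 3: the geometry of a flat letter.}
Fix $u,\ti u,\ell$ as in (P4). For each body of a flat letter choose a word $\y$ as in the definition, and put $x=x_u(\y)$. Call the prefixes ending at the start of a block, at the exit of its folds, or at its end, the \emph{nodes} of the body.

We have $|x-x_u'(\y)|\le\rho$, and $\rho_1$ is small. So at each node $v$ we have $|\Gamma_u(v)|\le Cr_v$, and $O_v$ contains $x'_u(\y)$ and a disk of radius $r_v/C$ about $x$, with $C$ basic. By \eqref{drift},
\begin{equation}\label{nearline}
\dist(\Delta_v(x),\ell)\le Cr_v\sigma_v+Cc_0D .
\end{equation}
Also $D_v\ge cD$, with $c$ depending on $\B$ but not on $c_0$. Indeed, $\sigma_v\geq c\sigma$ by Lemma \ref{poly}. By (P3), $\partial\Delta$ is within $O(\sigma)$ of a polynomial of degree less than $N$, so \eqref{nested} bounds its norm by a multiple of $\|\partial\Delta_v\|+\sigma$.

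Let $v$ be the exit of a pair of folds, and use the variable $\zeta=(\,\cdot-x_u(v))/r_v$. By Lemma \ref{pole},
\[
\partial\Delta_v=F+O\big(\eta(|\beta_1|+|\beta_2|)\big),\qquad F=P+\frac{\beta_1}{(\zeta-\zeta_1)^l}+\frac{\beta_2}{(\zeta-\zeta_2)^l},\qquad \sigma_v\le C\eta(|\beta_1|+|\beta_2|),
\]
where $\deg P<N$. We choose $1\ll|\zeta_*|\ll|\zeta_*'|$. Then $\zeta_1,\zeta_2$ stay in a bounded set, at distance at least $1$ from each other and from the domain. By linear independence and compactness, $|\beta_1|+|\beta_2|\le C\|F\|$. Hence $D_v\asymp\|F\|$ and $\sigma_v\le C\eta D_v$. The numerator of $F$ has degree at most $N+2l$. So there is $c_1=c_1(\tau)>0$ such that, for all small $\eta$,
\begin{equation}\label{zeros}
\{|\partial\Delta_v|<c_1D_v\}\ \text{ is covered by }N+2l\text{ disks of radius }\tau r_v .
\end{equation}

Let $i_0$ be the first block whose fold exit $v_0$ satisfies $|\partial\Delta_{v_0}(x)|\ge c_1D_{v_0}$, and put $i_0=\infty$ if there is none. Suppose $i_0<\infty$, and let $\xi$ be the value of $\partial\Delta_v(x)$ at the last node. By \eqref{nested}, $|\xi|\ge c_1D_{v_0}/2$ if $\eta$ is small.

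Let $v_1$ be the start of block $i_0+j$, and $v$ the start of a block $i\ge i_0+2j$. Then $\sigma_v\le\sigma_{v_1}\le2^{-j}D_{v_0}$ and $r_v\le C2^{-j}r_{v_1}$. By \eqref{nested}, $|\partial\Delta_{v_1}|\le CD_{v_0}$ on $O_{v_1}$. Cauchy's estimate and \eqref{nested} now give $|\partial\Delta_v-\xi|\le C2^{-j}D_{v_0}$ on $O_v$. We fix $j$, independent of $M_1$ and $M_2$, such that
\begin{equation}\label{linear}
\|\partial\Delta_v-\xi\|_{O_v}+\sigma_v\le r|\xi|\qquad\text{at the start of every block }i\ge i_0+2j .
\end{equation}
For small $c_0$, the right side of \eqref{nearline} is at most $Crr_v|\xi|$ at these nodes.

\smallskip\noindent\emph{Step 4: counting.}
Sort the bodies of flat letters into at most $CM$ classes, according to $i_0$ and to an angle $\phi$ of our finite set within $r$ of the direction of $\xi^{-1}\ell$. When $i_0=\infty$, use any fixed $\phi$.

Fix a class and the first $i-1$ blocks. We claim that, unless $i_0\le i<i_0+2j$, the $i$-th blocks occurring in the class have total probability at most the value of $m_i^\phi$ at any one of them. Here probabilities are taken before normalization.

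By Lemma \ref{dist}, the actual leaves and normalized scales at the start of the block differ from those of Step 1 by $O(\delta)=O(r)$, with basic constants. Since $|\Gamma_u(v)|\le Cr_v$ at all nodes, any two of these blocks satisfy
\[
|S_iX_1-S_i'X_1'|\le Kr/\tau,\qquad |S_iX-S_i'X'|\le Kr .
\]
If $i<i_0$, then after each possible fold exit the point $x$ lies in one of the disks \eqref{zeros}. By \eqref{frost}, the words $a^+,a'^+$ that allow this have probability at most $K\tau^{\alpha+\alpha'}$. This gives the first term of $m_i^\phi$. If $i\ge i_0+2j$, let $x,x^*$ be the points of two members of the class. The set $O_v$ is convex, so \eqref{nearline} and \eqref{linear} show that $x^*-x$ is within $Crr_v$ of $\R e^{\mathrm i\phi}$. This gives the second term, and proves the claim.

For the remaining $2j$ values of $i$ we use $1\le Cm_i^\phi$. Summing over one block at a time, starting with the last, we obtain
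\[
\sum_{\text{class}}\operatorname{Prob}(\text{body})\prod_i(m_i^\phi)^{-1}\le C^{2j}.
\]
By \eqref{keep}, the total weight of the flat letters is therefore at most
\[
CM^3\rho^{-2}r^{2M}e^{-M}=CM^3\rho_1^{-2(M_2+1)}e^{-M_1M_2}.
\]
This is less than $1/2$ if $e^{M_1/2}\ge\rho_1^{-4}$ and $M_2$ is large.

Finally, the pieces of all the bodies that yield one letter $b$ contain the points $x_u(b)$ and $x'_u(b)$. So these bodies satisfy $|X|,|X'|\le Cr$ at every step, and the same count gives $\varpi_b\le1/2$.
\end{proof}

From now on constants may depend on all the data of Proposition \ref{system}.

\subsection{Coordinates on the window}

\begin{lemma}\label{coord}
There is a bounded map $\Xi:\W\to\C^{N+3}$ with $|\Xi(u)-\Xi(\ti u)|\asymp\|\Delta\|+\sigma$. If the pasts of $u,\ti u$ share exactly $n$ final letters, then $\sigma\ge c^{n+1}$. If $T_bu,T_b\ti u\in\W$, then applying $T_b$ changes $|\Xi(u)-\Xi(\ti u)|$ and $D(u,\ti u)$ by bounded factors.
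\end{lemma}
\begin{proof}
Let $\varphi_u=k'^{-1}\circ\big((t+sk)/s'\big)$ on $\D_{1/20}$. Let $\Xi(u)$ consist of $\gamma(0)$, $\gamma'(0)$ and the $N$-jet of $\varphi_u$ at $0$. We have
\[
\Delta(t+sk(z))=\ti s'\big(\ti k'(\varphi_{\ti u}(z))-\ti k'(\varphi_u(z))\big).
\]
This is $\varphi_{\ti u}-\varphi_u$ times a holomorphic function bounded away from $0$ and $\infty$. So the $N$-jet of $\Delta$ at $t$ is comparable to that of $\varphi_{\ti u}-\varphi_u$ at $0$. By (P3), $\Delta$ is within $C\sigma$ of a polynomial of degree at most $N$, and $\sigma\asymp|\ti\gamma(0)-\gamma(0)|+|\ti\gamma'(0)-\gamma'(0)|$. The first assertion follows.

The second follows from (P1), (P3) and Lemma \ref{poly}. For the third, the new $\Delta$ is $\rho^{-1}\Delta_b(x_u'(b)+\rho\,\cdot)$. Apply \eqref{nested} and the equivalence of norms on polynomials of degree at most $N$.
\end{proof}

\section{Rigidity and stable intersection}\label{sec5}

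For a word $\y=b_1\cdots b_m$ let $T_\y=T_{b_m}\circ\dots\circ T_{b_1}$. The $t$-coordinate of $T_\y u$ is $\rho^{-m}\Gamma_u(\y)$. The weight $\varpi_\y(u)$ is the product of the successive weights, and is zero as soon as one of them is. For Radon measures on $\Omega\times\C$ define
\[
\PP\m=\sum_b(T_b)_*(\varpi_b\m).
\]
If $\m$ is invariant under translations of $t$, then so is $\PP\m$, and $\PP\m(\W)=\m(\W)$. No orbit enters $\W$ from outside. Hence the numbers $K_n=\sup_u\PP^n\delta_u(\W)$ are submultiplicative and at least $1$, and
\[
\chi_*:=\lim K_n^{1/n}=\inf K_n^{1/n}\ge1 .
\]

\begin{theorem}\label{rigid}
There is $\chi\in[0.9,\chi_*)$, with $\chi\neq1$, for which the following holds. Let $(\m_j)_{j\le0}$ be Radon measures with $\PP\m_{j-1}=\m_j$ and $\m_{-m}(\W)=O(\chi^{-m})$. Then every $\m_j$ is invariant under translations of $t$.
\end{theorem}

\begin{proof}
By Lemma \ref{coord} there is $C_3>1$ with $|\Xi(u)-\Xi(\ti u)|\le\rho\, C_3|\Xi(T_bu)-\Xi(T_b\ti u)|$. Choose $C_4$ such that, for all $n\ge1$, a set of diameter $C_3^n$ in $\C^{N+3}$ is a union of at most $C_4^n$ sets of diameter at most $1$. Take $\ve_0\in(0,0.1)$ with $C_4^{30\ve_0}<1.5$ and $\chi:=\chi_*e^{-\ve_0}\ne1$. Fix $n\ge15$ with $K_n\le(\chi_*e^{\ve_0})^n$.

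\smallskip\noindent\emph{Step 1: conditional measures.}
Disintegrate each $\m_j$ over $\Omega$ into nonzero Radon measures on $\C$, defined up to scalars. Let $\lf_\om$ be a measurable choice of those of $\m_0$. The maps $T_\y$, for words of length $m$, are injective and have disjoint images. All of them act on fibers with linear part $\rho^{-m}$. Hence, for $\m_{-m}$-almost every $u=(\om,t)$ and all words $\y,\y_0$ of length $m$ and positive weight,
\begin{equation}\label{equiv}
\lf_{T_\y\om}\ \text{ is proportional to the translate of }\lf_{T_{\y_0}\om}\text{ by }\rho^{-m}\big(\Gamma_u(\y)-\Gamma_u(\y_0)\big).
\end{equation}

The translations that preserve $\lf_\om$ up to a scalar form a closed group $\mathcal G_\om$. We first show that $\mathcal G_\om=\C$ almost everywhere. Otherwise, by Lusin's theorem, there are $\eta,R>0$ and a compact set $E\subset\Omega$ such that $\lf$ is vaguely continuous on $E$, each $\mathcal G_\om\cap\overline\D_\eta$ with $\om\in E$ lies in a real line, and $E_R=E\times\overline\D_R$ has positive measure. Normalize so that $\m_0(E_R)=1$, and regard $E_R$ as a probability space.

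Put $C_*=\m_0(\Omega\times\overline\D_{R+1})/\ve_0$ and $c_*=1/(100C_*)$. Choose a compact set $\mathcal K\supset E$ on which $\lf$ is continuous, with
\[
\m_0\big((\Omega\setminus\mathcal K)\times\overline\D_{R+1}\big)\le\ve_0c_* .
\]
Let $S_m(u)$, $S_m^+(u)$ and $S_m^-(u)$ be the masses that $\PP^m\delta_u$ gives to $E_R$, to $\Omega\times\overline\D_{R+1}$ and to $(\Omega\setminus\mathcal K)\times\overline\D_{R+1}$, respectively. They vanish outside $\W$ for $m\ge m_0$, where $m_0$ is a fixed multiple of $n$. Almost every point of $E_R$ has a unique $m$-th preimage $u_{-m}$, whose law is $S_m\m_{-m}$.

\smallskip\noindent\emph{Step 2: good times.}
Let $M$ be a large multiple of $n$. A multiple $m\le M$ of $n$ is \emph{good} for a point of $E_R$ if $m\ge\sqrt M$ and $u=u_{-m}$ satisfies:
\begin{enumerate}[(i)]
\item at least half of the weight $S_m(u)$ comes from words whose prefix $\pi$ of length $n$ has $S_{m-n}(T_\pi u)\le(3/2)^nS_m(u)$;
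\item $S_m^+(u)\le C_*S_m(u)$ and $S_m^-(u)\le c_*S_m(u)$;
\item $S_m(u)\ge e^{-M}$.
\end{enumerate}
By Markov's inequality, (ii) fails with probability at most $2\ve_0$. Condition (iii) fails with probability at most $e^{-M}\m_{-m}(\W)=o(1)$.

To treat (i), for $m\geq m_0+n$ put
\[
Y_m=\log\frac{S_m(u_{-m})}{K_n\,S_{m-n}(u_{-m+n})} .
\]
Given $u_{-m}=u$, the prefix $\pi$ has probability $\varpi_\pi(u)S_{m-n}(T_\pi u)/S_m(u)$. So $\mathbb Ee^{Y_m}\le1$. The function $e^Y-1-Y$ is nonnegative, and is at least $n/3$ for $Y\le-0.4n$. Hence
\[
\operatorname{Prob}(Y_m\le-0.4n)\le-3\,\mathbb EY_m/n .
\]
Since $K_n\geq1$ and $\log(3/2)>0.4$, condition (i) fails with at most twice this probability. The sum of the $Y_m$ telescopes, and Jensen's inequality gives
\[
\mathbb E\log S_M(u_{-M})\ge-\log\m_{-M}(\W)\ge M\log\chi-O(1).
\]
Thus $-\sum_m\mathbb EY_m\le2\ve_0M+O(1)$.

Altogether, the expected number of bad times is at most $15\ve_0M/n$ for large $M$. With probability at least $1/2$, there are at most $30\ve_0M/n$ of them.

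\smallskip\noindent\emph{Step 3: two orbits that separate at a good time.}
Among those points, take a set $F$ of probability at least $2^{-M/n}M^{-C}$ whose members have the same good times and have coordinates $(s,s',t)$ within $M^{-8}$ of each other. We may assume that \eqref{equiv} holds at all their preimages. By (P4), a given word of length $M$ ends the past with probability at most $2^{-M}\m_{-M}(\W)=O(1.8^{-M})$. So at least $1.7^M$ such words occur in $F$.

Fix a small $\eta_2>0$, independent of $M$, and put $\eta_1=C_3^{-n}\eta_2$. We claim that there are a good time $m$ and two points of $F$, with the same last $m$ letters, whose $m$-th preimages $u,\ti u$ satisfy
\begin{equation}\label{sep}
\eta_1\rho^m<|\Xi(u)-\Xi(\ti u)|\le\eta_2\rho^m .
\end{equation}

Call a subset of $F$ an $m$-\emph{cluster} if its members have the same last $m$ letters and their vectors $\rho^{-m}\Xi(u_{-m})$ form a set of diameter at most $\eta_1$. The set $F$ is a union of boundedly many $m_0$-clusters. By Lemma \ref{coord}, the members of an $m$-cluster have the same last $m+n$ letters, and their vectors at time $m+n$ form a set of diameter at most $\eta_2$. So an $m$-cluster is a union of at most $C_4^n$ clusters of time $m+n$. If the claim fails and $m+n$ is good, it is a single one. Then $F$ is a union of $O(C_4^{30\ve_0M})=O(1.5^M)$ clusters of time $M$. This contradicts the count of words, and proves the claim.

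\smallskip\noindent\emph{Step 4: the drift.}
Let $u=(\om,t)$ and $\ti u=(\ti\om,\ti t)$ be as in \eqref{sep}, and let $\y_0$ be the word leading both into $F$. By Lemma \ref{coord}, their pasts share at least $c\sqrt M$ final letters. Lemma \ref{dist} and the choice of $F$ then give $\dist(\om,\ti\om)\le CM^{-8}$. The same bound holds after applying any word.

Words of length $m$ in which some probability $p_b$ is below $e^{-M^2/2}$ have total weight $o(e^{-M})$. For all other words, (P2) gives $\varpi_\y(\ti u)\ge\varpi_\y(u)/2$. The same is true with $u$ and $\ti u$ exchanged.

Define the \emph{drift} $\tau(\y)=\rho^{-m}(\Gamma_{\ti u}(\y)-\Gamma_u(\y))$. By \eqref{drift} and \eqref{sep},
\[
|\tau(\y)|\le C\eta_2+o(1)<\min(\eta,1)
\]
whenever $T_\y u$ or $T_\y\ti u$ lies in $E_R$. Also $\tau(\y_0)=o(1)$, so \eqref{drift} gives $|\Delta(x_u(\y_0))|\le C\sigma+o(\rho^m)$. Hence $\|\Delta\|+\sigma\le CD+o(\rho^m)$, and \eqref{sep} yields
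\begin{equation}\label{Dbig}
D(u,\ti u)\ge c\,\eta_1\rho^m .
\end{equation}

By (ii) and (iii),
\[
S_m(\ti u)\le2S_m^+(u)+o(e^{-M})\le3C_*S_m(u).
\]
Consider the words counted in $S_m(u)$ for which $\varpi_\y(\ti u)=0$ or $T_\y\ti\om\notin\mathcal K$. Their weight is at most
\[
2S_m^-(\ti u)+o(e^{-M})\le0.1\,S_m(u).
\]
Remove them, and remove the words whose prefix violates the inequality in (i). There remains a set $\mathcal Y$ of words of weight at least $0.4\,S_m(u)$.

Let $\ell$ be a real line, and let $c_2>0$ be small and independent of $M$. Suppose that $\y\in\mathcal Y$ has $\dist(\tau(\y),\ell)\le c_2$. By \eqref{Dbig} and Lemma \ref{coord}, for each prefix $\pi$ of length $i<n$ the next letter of $\y$ is flat for $T_\pi u$, $T_\pi\ti u$ and $\rho^{m-i}\ell$. By (P4), the prefixes of length $n$ of these words have total weight at most $2^{-n}$. By (i), the words themselves have weight at most $(3/4)^nS_m(u)<0.4\,S_m(u)$. Applying this twice, we find $\y_1,\y_2\in\mathcal Y$ with
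\[
|\tau(\y_1)|>c_2,\qquad\dist\big(\tau(\y_2),\R\tau(\y_1)\big)>c_2 .
\]

Let $M\to\infty$ along a subsequence. For $i=0,1,2$, the points $T_{\y_i}\om\in E$ and $T_{\y_i}\ti\om\in\mathcal K$ have a common limit $\om_i\in E$. We may assume that $\tau(\y_i)\to\tau_i$ and $\rho^{-m}(\Gamma_u(\y_i)-\Gamma_u(\y_0))\to t_i$. Apply \eqref{equiv} to $u$ and to $\ti u$, and use the continuity of $\lf$ on $\mathcal K$. We find that $\lf_{\om_i}$ is proportional to the translates of $\lf_{\om_0}$ by $t_i$ and by $t_i+\tau_i$. So $\mathcal G_{\om_0}\cap\overline\D_\eta$ contains $\tau_1$ and $\tau_2$, which are independent over $\R$. This contradicts the choice of $E$.

\smallskip\noindent\emph{Step 5: conclusion.}
We now know that almost every $\lf_\om$ is a multiple of $e^{\operatorname{Re}(\xi_\om t)}d\operatorname{Leb}(t)$. Let $E=\{|\xi_\om|\ge\eta\}$, with $\eta>0$. On a fiber of $\m_{-m}$ that is sent into $E$, the conditional measure is exponential, with rate at least $\eta\rho^{-m}$. The part of the fiber sent into $E\times\D$ lies in $|t|\le0.006$. So it carries a fraction at most $C\exp(-c\eta\rho^{-m})$ of the mass of the fiber in $\W$. Therefore
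\[
\m_0(E\times\D)\le C\rho^{-2m}\exp(-c\eta\rho^{-m})\,\m_{-m}(\W)\longrightarrow0 .
\]
Hence $\xi_\om=0$ almost everywhere. Shifting the index gives the result for every $\m_j$.
\end{proof}

We deduce a form of stable intersection. An \emph{$\ve$-tree} is built from a root $u(\emptyset)\in\W$ of weight $1$ as follows. A node $u(\y)$ has one child $u(\y b)\in\Omega\times\C$ for each $b$ with $\varpi_b(u(\y))>0$, and the weight is multiplied by this number. The child has the same past as $T_bu(\y)$, and its coordinates $(s,s',t)$ are within $\ve$ of those of $T_bu(\y)$. If $u(\y)\notin\W$, the child equals $T_bu(\y)$.

\begin{proposition}\label{tree}
There are $u_*\in\W$ and $\ve_1>0$ such that every $\ve_1$-tree with root $u_*$ has an infinite path contained in $\W$.
\end{proposition}
\begin{proof}
Let $\mathcal N_j$ be the total weight of the nodes of depth $j$ that lie in $\W$. We claim that for some $n_1$ the following holds in every $(1/n_1)$-tree: if $j\ge n_1$ and
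\begin{equation}\label{pliss}
\mathcal N_j>0,\qquad \mathcal N_j\ge\chi^i\mathcal N_{j-i}\quad(1\le i\le n_1),
\end{equation}
then $\mathcal N_{j+1}\ge\chi\mathcal N_j$.

Otherwise, take counterexamples with $n_1\to\infty$. For $i\le1$, consider the weighted sum of the Dirac masses at the nodes of depth $j+i$, divided by $\mathcal N_j$. These measures are locally bounded, because a node with $|t|\le R$ has its ancestors in $\W$ after a number of steps depending only on $R$. Pass to vague limits $\m_i$. The weights are continuous, so $\PP\m_{i-1}=\m_i$. Moreover
\[
\m_{-i}(\W)\le\chi^{-i}\quad(i\geq1),\qquad\m_0(\overline\W)\ge1,\qquad\m_1(\W)\le\chi .
\]
By Theorem \ref{rigid}, $\m_{-1}(\W)=\m_0(\overline\W)=\m_1(\W)$. So $1\le\min(\chi,1/\chi)$, contrary to $\chi\ne1$. This proves the claim. It follows that \eqref{pliss}, once true, holds at all later depths.

Fix $\chi_1\in(\chi,\chi_*)$ and a large $n$. Choose $u_*$ whose exact tree has $\mathcal N_n\ge\chi_*^n/2$. Moving its $t$-coordinate slightly, we may assume that no node of depth at most $n$ lies on the boundary of $\W$. Let $j\le n$ maximize $\mathcal N_j\chi_1^{-j}$. Since $\mathcal N_j\le\rho^{-2j}$, we have $j\ge n_1$ if $n$ is large. Then \eqref{pliss} holds with strict inequalities. So it holds in every $\ve_1$-tree with root $u_*$, for small $\ve_1$. Such a tree has nodes in $\W$ at every depth, and K\"onig's lemma gives the path.
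\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec6}

We prove part (a). The orbits that follow bi-infinite words in the branches $a_b$ form a hyperbolic set, by Cauchy's estimates and the cone criterion. By (P1), it is conjugate to a full shift under an iterate of $H$. Its local stable and unstable manifolds are vertical and horizontal graphs, so it is homoclinically related to $p$. The same holds for the branches $a_b'$. Let $\hat\Lambda$ be a horseshoe of the original map containing these two sets and $\Lambda$.

Let $(s_*,s_*',t_*)$ be the coordinates of the configuration $u_*$ of Proposition \ref{tree}. Fix $\eta$ much smaller than $\ve_1$. Let $(a_*,a_*')$ be the product of the last $j$ letters of the past of $u_*$, with $j$ large.

For each small $r>0$, Lemma \ref{steer} provides words
\[
a=\oo^na_ra_*,\qquad a'=\oo^{n'}a_r'a_*',\qquad n,n'=O(\log(1/r)),
\]
with $a_r,a_r'$ in fixed finite sets, such that
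\begin{equation}\label{start}
|d(\te^{w_0},a)/r-s_*|<\eta,\qquad|Z_1d'(\te'^{z_0},a')/r-s_*'|<\eta .
\end{equation}
Indeed, $n$ brings the modulus into a fixed range and $a_r$ makes the final adjustment. Here we use that $a_r$ ends near $\te^0$, so that the factor contributed by $a_*$ is almost constant.

Only finitely many branches are involved. We mark their continuations to a nearby $G$ by a superscript. For $G=H_\mu$ with $|\mu|\le Cr^\varkappa$, each factor contributed by $\oo$ changes by $1+O(|\mu|)$. Hence
\begin{equation}\label{mult}
d^G(\te^{w_0},\oo^n)/d(\te^{w_0},\oo^n)=e^{O(n|\mu|)}\longrightarrow1\qquad(r\to0).
\end{equation}
So \eqref{start} holds for these maps, with $2\eta$ in place of $\eta$.

For a word $\y$ of length $i$, with components $a_\y,a_\y'$, consider the graphs
\[
x_\y(w)=c^G(\te^w,aa_\y)=A^G_{aa_\y}(0,w),\qquad x_\y'(z)=c'^G(\te'^z,a'a_\y').
\]
Let $\Phi_\y$ be the corresponding function \eqref{Phi}, on a small disk $U$ about $z_0$. When $r$ is small and $G$ is near $H$, all the $\Phi_\y$ are close to $-Z(\cdot,0)$, so Lemma \ref{crit} applies to them.

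\smallskip\noindent\emph{Choice of the parameters.}
For $G=H_\mu$, the graph $x_\emptyset$ differs from the local stable manifold of the continuation of $p$ by
\[
d^G(\te^w,\oo^n)\Big(c^G(\te^w\oo^n,a_ra_*)-\lim_ic^G(\te^w\oo^n,\oo^i)\Big).
\]
There is a similar formula for $x_\emptyset'$. Suppose that $U$ and $r$ are small and $|\mu|\le Cr^\varkappa$. By \eqref{mult} and Lemma \ref{dist},
\[
|\Phi_\emptyset-\Phi_\mu-rt_r|\le\eta r/2\quad\text{on }U,
\]
where $t_r$ is bounded and independent of $\mu$. Apply (U) to the disk of center $r(t_*-t_r)$ and radius $\eta r/2$, and then Lemma \ref{crit}. We obtain a disk $\mathcal D_r\subset\D_{Cr^\varkappa}$, of radius $cr^\varkappa$, of parameters for which $\Phi_\emptyset$ has a critical value $v_\emptyset$ with
\begin{equation}\label{start2}
|v_\emptyset/r-t_*|<2\eta .
\end{equation}

\smallskip\noindent\emph{Persistence.}
Let $\mu\in\mathcal D_r$. Both \eqref{start}, with $2\eta$, and \eqref{start2} remain true for every $G\in Aut(\C^2)$ close enough to $H_\mu$. Fix such a $G$. Starting from $v_\emptyset$, choose critical values $v_\y$ of $\Phi_\y$ successively by Lemma \ref{crit}. Put
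\[
s(\y)=\frac{d^G(\te^{w_0},aa_\y)}{r\rho^i},\qquad s'(\y)=\frac{Z_1d'^G(\te'^{z_0},a'a_\y')}{r\rho^i},\qquad t(\y)=\frac{v_\y}{r\rho^i}.
\]
Let $\te(\y),\te'(\y)$ be the leaves of $H$ determined by the past of $u_*$ followed by $\y$. By the contraction in Lemma \ref{dist}, the leaf $(\te^waa_\y)^G$ is as close as we wish to $\te(\y)$, uniformly in $\y$, when $j$ is large and $G$ is near $H$. Moreover,
\[
x_{\y b}(w)-x_\y(w)=d^G(\te^w,aa_\y)\,c^G\big((\te^waa_\y)^G,a_b\big),
\]
and the first factor is $r\rho^is(\y)(1+O(|w-w_0|))$. The same holds on the primed side. So, as long as $|s(\y)|,|s'(\y)|\le2$,
\begin{align*}
\frac{\Phi_{\y b}-\Phi_\y}{r\rho^i}&=s(\y)\,c(\te(\y),a_b)-s'(\y)\,c'(\te'(\y),a_b')+o(1)\quad\text{on }U,\\
s(\y b)&=\rho^{-1}s(\y)\,d(\te(\y),a_b)+o(1),
\end{align*}
and likewise for $s'$. The errors are uniformly small when $j$ is large, $U$ and $r$ are small, and $G$ is near $H$.

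By Lemma \ref{crit}, the numbers $(s(\y),s'(\y),t(\y))$ therefore follow the maps $T_b$ with errors less than $\min(\ve_1,\delta/2)$. Since $\eta$ is small, this remains true if the initial values are replaced by $(s_*,s_*',t_*)$. By (P1), the scales stay within $\delta$ of $1$ along words of positive weight. Continuing by the exact maps outside $\W$, we get an $\ve_1$-tree with root $u_*$.

Proposition \ref{tree} gives an infinite word along which $t(\y)$ is bounded, so that $v_\y\to0$. Along this word the graphs $x_\y$ and $x_\y'$ converge to disks in $W^s(\hat\Lambda_G)$ and $W^u(\hat\Lambda_G)$. The limit of $\Phi_\y$ has $0$ as a critical value, so the two laminations are tangent.

Thus $\mathcal D_r\subset C_{pers}(\hat\Lambda)$ for all small $r$. Since $\mathcal D_r$ has radius $cr^\varkappa$ and lies in $\D_{Cr^\varkappa}$, part (a) follows. \qed

\section*{Appendix}

We prove part (b) of Theorem \ref{main}, which shows that the hypothesis on the dimension is necessary. The covering argument goes back to \cite{PT}. To produce the perturbations we use Beurling's uniqueness theorem for Wolff--Denjoy series (see \cite{Si} for a sharper form):
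\begin{quote}
If $(z_i)$ is a bounded sequence of distinct complex numbers, $(\beta_i)$ decays exponentially, and $\sum_i\beta_i/(z-z_i)=0$ for all large $z$, then all $\beta_i$ vanish.
\end{quote}

Suppose $HD(\Lambda)<2$, and work in a neighborhood of $H$ where $HD(\Lambda_G)<2$. Using closed local invariant manifolds, let $\mathcal T_n$ be the closed set of those $G$ for which $G^n(W^u_{loc}(\Lambda_G))$ is tangent to $W^s_{loc}(\Lambda_G)$. Every map with a tangency between the laminations lies in some $\mathcal T_n$. Since $Aut(\C^2)$ is a Baire space, it suffices to show that each $\mathcal T_n$ has empty interior.

Let $G\in\mathcal T_n$, and let $(q_i)_{i\in\mathbb Z}$ be the orbit of a tangency. It is bounded and not periodic. Let $\xi_0\ne0$ be a covector at $q_0$ that vanishes on the common tangent line, and put $\xi_i=\xi_0\circ DG^{-i}(q_i)$. By hyperbolicity, $\xi_i$ decays exponentially as $i\to\pm\infty$.

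Choose linear coordinates $(z,w)$ in which the first coordinates $z_i$ of the $q_i$ are distinct and $\xi_0(\partial_w)\ne0$. By the theorem quoted, there is a polynomial $P$ with
\[
\sum_{i\in\mathbb Z}\xi_i(\partial_w)P(z_i)\ne0 .
\]
Compose $G$ with the shear $(z,w)\mapsto(z,w+\tau P(z))$. The first variation of an orbit satisfies $\dot q_i=DG\,\dot q_{i-1}+P(z_i)\partial_w$. Apply $\xi_i$ and sum. The terms with $i\le0$ give the speed of the unstable leaf at $q_0$, and those with $i>0$ give minus the speed of the stable leaf. So the two leaves move with nonzero relative speed.

The tangencies that define $\mathcal T_n$ form a compact set. Hence there are polynomials $P_1,\dots,P_k$ with the following property. Let $G_\tau$ be the composition of $G$ with the shear by $\sum\tau_jP_j$. For small $\tau$, all these tangencies of $G_\tau$ lie in finitely many small neighborhoods of tangencies of $G$. In each neighborhood, the function $\Phi(y,\tau)$ measuring the separation of a pair of leaves has $\partial_{\tau_j}\Phi\ne0$ for some fixed $j$.

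Fix one neighborhood and the parameters other than $\tau_j$. For each pair of leaves, solve $\Phi=0$ as $\tau_j=T(y)$. The tangency parameters are the critical values of $T$. Tangencies have finite order, so $T$ is close to a fixed nonconstant function and has boundedly many critical values.

Choose $\alpha$ with $HD(\Lambda_G)<\alpha<2$. For $\tau$ in a small ball, products of Markov cylinders divide the pairs of leaves into $O(r^{-\alpha})$ classes, in each of which $T$ varies by at most $r$. By Lemma \ref{crit}, the tangency parameters $\tau_j$ are covered by $O(r^{-\alpha})$ disks of radius $r$. So they have zero area. By Fubini's theorem, $G_\tau\notin\mathcal T_n$ for almost every small $\tau$. \qed

\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem{An} D. V. Anosov, \emph{Extension of zero-dimensional hyperbolic sets to locally maximal ones}, Sb. Math. 201 (2010), 935--946.

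\bibitem{AM1} H. Ara\'ujo and C. G. Moreira, \emph{Stable intersections of conformal Cantor sets}, arXiv:1910.03715.

\bibitem{AM2} H. Ara\'ujo and C. G. Moreira, \emph{Stable intersections of Cantor sets and positive density of persistent tangencies for homoclinic bifurcations of automorphisms of $\C^2$}, arXiv:1912.09548.

\bibitem{AMZ} H. Ara\'ujo, C. G. Moreira and A. Zamudio Espinosa, \emph{Stable intersections of regular conformal Cantor sets with large Hausdorff dimensions}, arXiv:2102.07283.

\bibitem{BLS} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV}, Invent. Math. 112 (1993), 77--125.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011), 1111--1162.

\bibitem{Bi} S. Biebler, \emph{A complex gap lemma}, Proc. Amer. Math. Soc. 148 (2020), 351--364.

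\bibitem{Bu} G. T. Buzzard, \emph{Infinitely many periodic attractors for holomorphic maps of 2 variables}, Ann. of Math. 145 (1997), 389--417.

\bibitem{Du} R. Dujardin, \emph{Degenerate homoclinic bifurcations in complex dimension 2}, arXiv:2306.08160.

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012), 1001--1059.

\bibitem{Mo} C. G. Moreira, \emph{Stable intersections of Cantor sets and homoclinic bifurcations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996), 741--781.

\bibitem{MY1} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001), 45--96.

\bibitem{MY2} C. G. Moreira and J.-C. Yoccoz, \emph{Tangences homoclines stables pour des ensembles hyperboliques de grande dimension fractale}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 1--68.

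\bibitem{Ne} S. Newhouse, \emph{The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES 50 (1979), 101--151.

\bibitem{PT} J. Palis and F. Takens, \emph{Hyperbolicity and the creation of homoclinic orbits}, Ann. of Math. 125 (1987), 337--374.

\bibitem{PY} J. Palis and J.-C. Yoccoz, \emph{Non-uniformly hyperbolic horseshoes arising from bifurcations of Poincar\'e heteroclinic cycles}, Publ. Math. IH\'ES 110 (2009), 1--217.

\bibitem{PS} Y. Peres and P. Shmerkin, \emph{Resonance between Cantor sets}, Ergodic Theory Dynam. Systems 29 (2009), 201--221.

\bibitem{Pe} Ya. Pesin, \emph{Dimension theory in dynamical systems}, University of Chicago Press, 1997.

\bibitem{Ra} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983), 277--313.

\bibitem{Si} R. V. Sibilev, \emph{A uniqueness theorem for Wolff--Denjoy series}, St. Petersburg Math. J. 7 (1996), 145--168.

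\end{thebibliography}
\end{document}
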